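\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb,geometry,enumitem,hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ent}{\mathrm{Ent}_\mu}
\newcommand{\D}{\mathcal D}
\newcommand{\Cont}{\mathrm{Cont}}

\newtheorem{thm}{Theorem}
\newtheorem{assu}{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Logarithmic Sobolev inequalities for non-reversible spin systems. Application to non-equilibrium steady states.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider spin systems with finite range and positive flip rates on graphs of subexponential growth, such as $\Z^d$. Neither detailed balance nor a Gibbs property of the stationary measure is assumed. We prove that, if two copies driven by the same noise contract in mean Hamming distance at some time, then the stationary measure satisfies a logarithmic Sobolev inequality, uniformly in the volume. This covers the whole of Liggett's regime $M<\varepsilon$, and shows that for non-reversible attractive systems the inequality is equivalent to exponential ergodicity. It applies for instance to the contact process with spontaneous infection, for all values of the parameters. The growth condition cannot be replaced by a bound on the degrees, even for the Poincaré inequality.
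\end{abstract}

\section{Introduction}

\subsection{Known results for reversible spin systems}

A spin system on a set of sites $V$ is a Markov process on $\Omega=\{-1,1\}^V$ with generator
\begin{equation}\label{eq:L}
Lf(\sigma)=\sum_{x\in V}c_x(\sigma)\nabla_xf(\sigma),\qquad \nabla_xf(\sigma)=f(\sigma^x)-f(\sigma),
\end{equation}
where $\sigma^x$ is $\sigma$ with the spin at $x$ reversed. A stationary measure $\mu$ satisfies a logarithmic Sobolev inequality if, for all local functions $f$,
\begin{equation}\label{eq:LSI}
\Ent(f^2)\ \leqslant\ C_{LS}\,\D(f),\qquad \D(f):=\sum_{x\in V}\mu\big((\nabla_xf)^2\big).
\end{equation}
When $V$ is finite, the point is to have a constant that does not depend on $|V|$. The inequality then gives hypercontractivity, and exponential decay of the variance and of the relative entropy, at rates that do not depend on the volume.

For reversible systems on $\Z^d$, $\mu$ is a Gibbs measure, and \eqref{eq:LSI} follows from spatial mixing conditions by the theorems of Stroock and Zegarlinski \cite{SZ}, Lu and Yau \cite{LY}, and Martinelli and Olivieri \cite{MO}. More recently, Blanca et al.\ \cite{Blanca} and Liu \cite{Liu} deduced entropy inequalities for Gibbs measures from the existence of a contractive coupling. All these proofs condition $\mu$ on some of the spins, and use that the result is again a Gibbs measure with the same interaction.

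\subsection{A motivating example without detailed balance}

In the contact process with spontaneous infection, the rates on $\Z^d$ are
\begin{equation}\label{eq:contact}
c_x(\sigma)=\begin{cases}1&\text{if }\sigma_x=1,\\ h+\beta\,\#\{y\sim x:\sigma_y=1\}&\text{if }\sigma_x=-1,\end{cases}
\end{equation}
with $h,\beta>0$. A short coupling argument shows that each spin forgets the initial condition at rate $h$, however large $\beta$ is. So there is a unique stationary measure, and one expects \eqref{eq:LSI} to hold.

However, the process is not reversible, and there is no formula for $\mu$ or for its conditional probabilities. The time-reversed process, whose rates are $c_x(\sigma^x)\mu(\sigma^x)/\mu(\sigma)$ in finite volume, has no reason to be local. The same difficulty arises for voter and majority rules with noise, and for Ising spins in contact with two heat baths.

\subsection{From couplings to entropy: the general question}

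For such models, couplings are often the only available information. The question we address is whether they are enough to give \eqref{eq:LSI}.

For diffusions with a contractive drift the answer is yes, with or without reversibility \cite{BGL,CG}. Two solutions driven by the same noise get closer almost surely, which gives a pointwise gradient bound for the semigroup. For Markov chains, the corresponding question is known as the Peres--Tetali conjecture, see \cite{ELL}. It asks whether positive curvature in the sense of Ollivier \cite{Ollivier} implies entropy decay at a comparable rate. This is false for general chains \cite{Munch}. The positive result of Caputo, Münch and Salez \cite{CMS} requires couplings of both the chain and its time reversal, with an almost sure condition on one of them.

For non-reversible spin systems, Gaussian concentration of $\mu$ is known under Liggett's condition $M<\varepsilon$ \cite{CCR}, and cluster expansions give a Gibbsian description of $\mu$ when the spins are almost independent \cite{MN}. We know of no general criterion for \eqref{eq:LSI} beyond this perturbative regime, even under $M<\varepsilon$.

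The obstacle is that contraction only holds on average. The effect of a flip survives up to time $t$ with a small probability, but the test function may be concentrated on this event. Moreover, comparing two configurations that differ on a set $D$ costs a factor exponential in $|D|$, and $|D|$ may be of order $t^d$.

\subsection{Contributions and plan of the article}

We prove the following.
\begin{itemize}
\item On graphs of subexponential growth, contraction of the parallel coupling implies \eqref{eq:LSI}, with no assumption on $\mu$. For monotone systems, both properties are equivalent to exponential ergodicity (Theorem~\ref{thm:main}).
\item On general graphs of bounded degree, contraction does not even imply a uniform Poincaré inequality (Proposition~\ref{prop:counter}). This cannot happen in the reversible case.
\item The inequality holds under $M<\varepsilon$, under positive Ollivier curvature, for the process \eqref{eq:contact} with arbitrary $h,\beta>0$, and for small perturbations of all these systems (Proposition~\ref{prop:criteria} and Corollary~\ref{cor:contact}).
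\end{itemize}

Section~\ref{sec:general} contains the main theorem, the proofs of its easier implications, and the counterexample. The central implication is proved in Section~\ref{sec:proof}. There, the entropy is written as the time integral of its dissipation, which is split according to the size of the increments $\nabla_x\ln P_tf$. The large increments are treated by a control argument in Section~\ref{sec:large}, and the small ones by a local integration by parts formula in Section~\ref{sec:small}. Applications are given in Section~\ref{sec:appli}.

\subsection*{Notations}

In a graph $V$, $x\sim y$ means that $x$ and $y$ are neighbours, and $B(x,r)$ is the closed ball of radius $r$. The number of sites at which $\sigma$ and $\sigma'$ differ is $d_H(\sigma,\sigma')$. A function is local if it depends on finitely many spins. We write $\Ent(f)=\mu(f\ln f)-\mu(f)\ln\mu(f)$, $\|\cdot\|_p$ for the norm of $L^p(\mu)$, and $H(\cdot|\cdot)$ for the relative entropy. Finally, for $q>0$,
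\[\ell(q)=q\ln q-q+1,\qquad\text{so that}\qquad 0\leqslant \ell(q)\leqslant(q-1)^2 .\]

\section{Contractive spin systems}\label{sec:general}

Let $V$ be a finite or countable graph. For $x\in V$ and $u\in[0,1]$, we are given an update $\varphi_{x,u}:\Omega\to\Omega$ with $\varphi_{x,u}\sigma\in\{\sigma,\sigma^x\}$. The choice between these two values is a measurable function of $u$ and of the spins in $B(x,1)$. The flip rate $c_x(\sigma)\leqslant 1$ is the Lebesgue measure of $\{u:\varphi_{x,u}\sigma=\sigma^x\}$.

\begin{assu}\label{assu}
There is $\kappa>0$ such that $c_x(\sigma)\geqslant\kappa$ for all $x,\sigma$. There is a non-decreasing function $v$, with $\ln v(r)=o(r)$ as $r\to\infty$, such that $|B(x,r)|\leqslant v(r)$ for all $x,r$. We set $\Delta=v(1)$.
\end{assu}

A \emph{mark} $(x,s,u)\in V\times\R_+\times[0,1]$ is the instruction to apply $\varphi_{x,u}$ at time $s$. Let $\Phi_t\sigma$ be the state at time $t$ when the initial state is $\sigma$ and the marks form a Poisson process of intensity $1$. This is the process with generator \eqref{eq:L}, and $P_t$ denotes its semigroup. The pair $(\Phi_t\sigma,\Phi_t\sigma')$ is the \emph{parallel coupling}.

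The main example is that of \emph{threshold updates}, which set the spin at $x$ to $1$ if $u\leqslant p_x(\sigma)$ and to $-1$ otherwise. Every system with finite range and bounded rates can be put in this form. To do so, join by an edge the sites that are within range of each other, and slow down time so that $c_x\leqslant1/2$. Then take $p_x(\sigma)=c_x(\sigma)$ if $\sigma_x=-1$ and $p_x(\sigma)=1-c_x(\sigma)$ if $\sigma_x=1$. The parallel coupling is then the basic coupling of \cite[Chapter III]{Liggett}. If the rates are attractive, these updates are \emph{monotone}, meaning that they preserve the coordinatewise order. For threshold updates, the probability $m_x(t)$ that $\Phi_t\sigma$ and $\Phi_t\sigma'$ differ at $x$ satisfies
\begin{equation}\label{eq:threshold}
m_x'(t)=-m_x(t)+\E\,|p_x(\Phi_t\sigma)-p_x(\Phi_t\sigma')| .
\end{equation}

We use the finite speed of propagation in the following standard form.

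\begin{lem}\label{lem:speed}
Consider two evolutions on $[0,t]$ whose marks are subsets of one Poisson process of intensity $b$. For $x\in V$ and $k\geqslant1$ there is an event $\mathcal A(x,k)$, which depends only on this Poisson process and decreases with $k$, such that
\[\PP(\mathcal A(x,k))\leqslant 2e^{e\Delta bt-k}\]
and such that, outside $\mathcal A(x,k)$, almost surely:
\begin{enumerate}[label=(\alph*)]
\item if the evolutions have the same marks and initially differ only at $x$, then they agree outside $B(x,k)$ at all times;
\item if they have the same initial spins and the same updates in $B(x,k)$, then they agree at $x$ at all times.
\end{enumerate}
\end{lem}

\begin{proof}
Call chain a sequence of marks with increasing times whose consecutive sites are neighbours. Let $\mathcal A(x,k)$ be the event that a chain of $k$ marks starts or ends in $B(x,1)$. The expected number of such chains is at most $2(\Delta bt)^k/k!\leqslant2e^{e\Delta bt-k}$. At a site where the initial spins and the updates are the same, the first disagreement requires a mark and an earlier disagreement at a neighbour. Following disagreements backwards in time thus produces a chain, which proves (a) and (b).
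\end{proof}

We set $k_t=\lceil2e\Delta t\rceil$. When $b=1$ and $k\geqslant k_t$, we have $\PP(\mathcal A(x,k))\leqslant2e^{-k/2}\leqslant2e^{-t}$.

Let $\mathcal C$ be the set of continuous functions with $\sum_x\|\nabla_xf\|_\infty<\infty$. It is preserved by $P_t$ and contained in the domain of $L$. Stationary probability measures exist, and they satisfy $\mu(Lf)=0$ for $f\in\mathcal C$, see \cite[Chapter I]{Liggett}. For local $f$ and $\tau<\infty$, Lemma~\ref{lem:speed} gives
\begin{equation}\label{eq:summable}
\sum_{x}\sup_{t\leqslant\tau}\|\nabla_xP_tf\|_\infty<\infty .
\end{equation}

\subsection{Main result}

For $t_0>0$, the contraction condition is
\begin{equation}
a(t_0)\leqslant\frac14,\qquad\text{where}\quad a(t):=\sup_{\sigma\in\Omega,\,x\in V}\E\,d_H(\Phi_t\sigma,\Phi_t\sigma^x).\tag{$\Cont(t_0)$}
\end{equation}
The triangle inequality gives $\E\,d_H(\Phi_t\sigma,\Phi_t\sigma')\leqslant a(t)d_H(\sigma,\sigma')$, which is the path coupling argument of \cite{BD}. Hence $a(t+s)\leqslant a(t)a(s)$, and the condition holds for some $t_0$ as soon as $a(t)<1$ for one $t$. The distance is allowed to grow at short times. Since $a$ is bounded on $[0,t_0]$ by Lemma~\ref{lem:speed}, $\Cont(t_0)$ implies that $a$ decays exponentially.

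\begin{thm}\label{thm:main}
Under Assumption~\ref{assu}, consider the following statements.
\begin{enumerate}[label=(\roman*)]
\item $\Cont(t_0)$ holds for some $t_0>0$.
\item There are $C,\rho>0$ such that, for all $\sigma,\sigma',x$ and $t$,
\[\PP\big((\Phi_t\sigma)_x\neq(\Phi_t\sigma')_x\big)\leqslant Ce^{-\rho t}.\]
\item Some stationary measure $\mu$ satisfies \eqref{eq:LSI} with $C_{LS}<\infty$.
\item For some stationary measure $\mu$ and some $\lambda>0$, for all continuous $f$ and all $t$,
\[\|P_tf\|_{2e^{\lambda t}}\leqslant\|f\|_2,\qquad\|P_tf-\mu(f)\|_2\leqslant e^{-\lambda t}\|f\|_2 .\]
\item There are $C,\rho>0$ such that, for all $\sigma,\sigma',x$ and $t$,
\[|\E(\Phi_t\sigma)_x-\E(\Phi_t\sigma')_x|\leqslant Ce^{-\rho t}.\]
\end{enumerate}
Then $(i)\Leftrightarrow(ii)\Rightarrow(iii)\Rightarrow(iv)\Rightarrow(v)$, and under $(i)$ the stationary measure is unique. If the updates are monotone, the five statements are equivalent. In each implication, the constants in the conclusion depend only on $\kappa$, $v$ and the constants in the hypothesis.
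\end{thm}

\noindent\textbf{Remarks:}
\begin{itemize}
\item The new implication is $(i)\Rightarrow(iii)$. The step $(iii)\Rightarrow(iv)$ is Gross's argument \cite{Gross}, in the non-reversible form of \cite{DSC}. The step $(iv)\Rightarrow(v)$ follows the method of \cite{HS,SZ}. We include both for completeness.
\item The rates need not be translation invariant. No assumption is made on the dynamics with frozen boundary spins.
\item Our bound on $C_{LS}$ is far from the contraction rate, and we make no claim about the optimal constant. For updates that are not monotone, we do not know whether exponential ergodicity alone implies $(iii)$.
\end{itemize}

\begin{proof}
The implication $(i)\Rightarrow(iii)$ is proved in Section~\ref{sec:proof}. Here we prove the others.

\medskip
\noindent\textbf{Implication $(i)\Rightarrow(ii)$.} Let $\sigma''$ be equal to $\sigma'$ in $B(x,k_t)$ and to $\sigma$ elsewhere. Compare $\sigma$ with $\sigma''$ by path coupling, and $\sigma''$ with $\sigma'$ by Lemma~\ref{lem:speed}(b). The probability in $(ii)$ is then at most $v(k_t)a(t)+2e^{-t}$, which decays exponentially because $v$ is subexponential. It follows from $(ii)$ that $P_tf\to\mu(f)$ uniformly for every local $f$ and every stationary $\mu$. In particular $\mu$ is unique.

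\medskip
\noindent\textbf{Implication $(ii)\Rightarrow(i)$.} Use $(ii)$ inside $B(x,k_t)$ and Lemma~\ref{lem:speed}(a) outside:
\[a(t)\leqslant Cv(k_t)e^{-\rho t}+2\sum_{k\geqslant k_t}v(k+1)e^{-k/2}\ \underset{t\to\infty}{\longrightarrow}\ 0 .\]

\medskip
\noindent\textbf{Implication $(iii)\Rightarrow(iv)$.} The inequality \eqref{eq:LSI} extends to $\mathcal C$ by dominated convergence. For $g\in\mathcal C$, stationarity gives
\[\mathcal E(g):=-\mu(gLg)=\frac12\sum_x\mu\big(c_x(\nabla_xg)^2\big)\geqslant\frac\kappa2\D(g).\]
So $\lambda\Ent(g^2)\leqslant2\mathcal E(g)$ with $\lambda=\kappa/C_{LS}$. Linearising around the constants gives $\lambda\mathrm{Var}_\mu(g)\leqslant\mathcal E(g)$, and hence the decay in $L^2$.

Now let $f\in\mathcal C$ be positive, $f_t=P_tf$ and $p=2e^{\lambda t}$. Since $r\mapsto r^{p/2}$ is convex, $f_t^{p-1}Lf_t\leqslant\frac2pf_t^{p/2}L(f_t^{p/2})$. Therefore
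\[\mu(f_t^p)\frac{\dd}{\dd t}\ln\|f_t\|_p=\frac\lambda p\Ent(f_t^p)+\mu(f_t^{p-1}Lf_t)\leqslant\frac1p\Big(\lambda\Ent(f_t^p)-2\mathcal E(f_t^{p/2})\Big)\leqslant0 .\]
The general case follows by density and from $|P_tf|\leqslant P_t|f|$.

\medskip
\noindent\textbf{Implication $(iv)\Rightarrow(v)$.} Let $g(\sigma)=\sigma_x-\mu(\sigma_x)$ and $p=2e^{\lambda t}$, so that $\|P_{2t}g\|_p\leqslant\|P_tg\|_2\leqslant e^{-\lambda t}$. Fix $\sigma$, and consider the cylinder of configurations that agree with $\sigma$ on $B(x,k_{2t})$. By Lemma~\ref{lem:speed}(b), $P_{2t}g$ varies by at most $4e^{-t}$ on it. By Corollary~\ref{cor:harnack} below, which uses only Assumption~\ref{assu}, freeing one spin multiplies the measure of a cylinder by at most $1+K$. So our cylinder has measure at least $(1+K)^{-v(k_{2t})}$, and
\[|P_{2t}g(\sigma)|\leqslant4e^{-t}+(1+K)^{v(k_{2t})/p}e^{-\lambda t}.\]
The exponent $v(k_{2t})/p$ is bounded in $t$, which gives $(v)$.

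\medskip
\noindent\textbf{Implication $(v)\Rightarrow(ii)$ for monotone updates.} Every trajectory lies between those started from the constant configurations $-\mathbf 1$ and $\mathbf 1$. Thus the probability in $(ii)$ is at most $\frac12\big(\E(\Phi_t\mathbf 1)_x-\E(\Phi_t(-\mathbf 1))_x\big)$.
\end{proof}

\subsection{Decay of the relative entropy}

The following consequence is standard, see \cite{DSC}.

\begin{prop}
Suppose that $V$ is finite and that Assumption~\ref{assu} and $\Cont(t_0)$ hold. There is $\lambda>0$, depending only on $\kappa,v,t_0$, such that $H(\nu P_t|\mu)\leqslant e^{-\lambda t}H(\nu|\mu)$ for all initial laws $\nu$ and all $t\geqslant0$.
\end{prop}

\begin{proof}
For $t>0$, the density $g$ of $\nu P_t$ with respect to $\mu$ is positive. Since $\ln r\leqslant2(\sqrt r-1)$,
\[\frac{\dd}{\dd t}H(\nu P_t|\mu)=\mu(gL\ln g)\leqslant-2\mathcal E(\sqrt g)\leqslant-\lambda H(\nu P_t|\mu).\qedhere\]
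\end{proof}

\subsection{Discussion on graphs of exponential growth}

For a reversible chain, a contractive coupling implies a Poincaré inequality whatever the underlying graph is \cite{Ollivier}. Without reversibility this is false, even when the distance contracts from time zero.

\begin{prop}\label{prop:counter}
There is a sequence, indexed by $m\geqslant1$, of spin systems on finite graphs of uniformly bounded degree such that $c_x\geqslant1/4$, $a(t)\leqslant e^{-t/2}$ for all $t$, and
\[\sup_f\frac{\mathrm{Var}_\mu(f)}{\D(f)}\geqslant2^{m-2}.\]
\end{prop}

\begin{proof}
Let $k=128$ and $n=k^2$. The graph is the disjoint union of the layers
\[V_j=\{1,\dots,k\}^j\times\{1,\dots,n\}^{m-j},\qquad0\leqslant j\leqslant m.\]
For $j\geqslant1$, the \emph{inputs} of $y\in V_j$ are the $n$ sites of $V_{j-1}$ that agree with $y$ in all coordinates but the $j$-th. We join each site to its inputs. A site is an input of at most $k$ sites, so the degrees are at most $n+k$. We take threshold updates, with $p_y=1/2$ on $V_0$ and otherwise
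\[p_y(\sigma)=\frac12+\frac14\sin\Big(\frac1k\sum_{z\text{ input of }y}\sigma_z\Big).\]
Flipping one input changes $p_y$ by at most $1/(2k)$. Summing \eqref{eq:threshold} over the sites thus gives $a(t)\leqslant e^{-t/2}$.

The ancestors of a site are the site itself, its inputs, their inputs, and so on. Distinct inputs of $y$ have disjoint sets of ancestors. These sets evolve autonomously, so they are independent under $\mu$. Every spin is centred, by symmetry.

Let $x\in V_0$ be an ancestor of $y\notin V_0$, through the input $z$. The relation $\mu(L(\sigma_x\sigma_y))=0$ and the independence just noted give
\[\mu(\sigma_x\sigma_y)=\frac12\mu\big(\sigma_x(2p_y-1)\big)=\alpha\,\mu(\sigma_x\sigma_z),\qquad\alpha=\frac14\sin(1/k)\cos(1/k)^{n-1}.\]
Since $\tan(1/k)\geqslant1/k$ and $\cos(1/k)^n\geqslant1/2$, we have $\alpha\geqslant1/(8k)$.

Let $S_j=\sum_{y\in V_j}\sigma_y$. Every site of $V_0$ is an ancestor of every site of $V_m$, so $\mu(S_0S_m)=n^mk^m\alpha^m$, while $\mu(S_0^2)=n^m$. By the Cauchy--Schwarz inequality,
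\[\mathrm{Var}_\mu(S_m)\geqslant k^m(nk\alpha^2)^m\geqslant k^m(k/64)^m=2^mk^m .\]
On the other hand, $\D(S_m)=4k^m$.
\end{proof}

\section{From contraction to the logarithmic Sobolev inequality}\label{sec:proof}

In this section we prove $(i)\Rightarrow(iii)$. Assumption~\ref{assu} is in force, and from Section~\ref{sec:large} on so is $\Cont(t_0)$. The letter $C$ denotes constants that depend only on $\kappa$, $v$ and $t_0$.

Fix a stationary measure $\mu$ and a positive local function $f$ with $\mu(f)=1$. Set
\[f_t=P_tf,\qquad q_x(t,\sigma)=\frac{f_t(\sigma^x)}{f_t(\sigma)},\qquad I(t)=\sum_x\mu\big(f_t\,c_x\,\ell(q_x(t,\cdot))\big).\]
Since $\mu(L(f_t\ln f_t))=0$, we have
\begin{equation}\label{eq:dissipation}
\frac{\dd}{\dd t}\Ent(f_t)=-I(t).
\end{equation}
For $\delta\in(0,1)$, write $I=I_\leqslant+I_>$, where the two parts are obtained by inserting the indicators of $|q_x-1|\leqslant\delta$ and of $|q_x-1|>\delta$. We will show that a fixed proportion of the entropy is dissipated in a bounded time, and that the dissipation over a bounded time is controlled by $\D(\sqrt f)$. We start with the second point.

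\subsection{Estimates in bounded time}

Let $\gamma$ be a trajectory on $[0,t]$, and let $N_y$ be its number of jumps at the site $y$. Set
\[W_y(\gamma)=\exp\Big(\int_0^t(1-c_y(\gamma_s))\dd s\Big)\prod_{s\text{ jump time of }y}c_y(\gamma_{s-}).\]
In a finite system, $\prod_yW_y$ is the density of the law of the trajectory with respect to independent flips at rate $1$.

Let $B\subset V$ be finite, let $\bar B=\bigcup_{x\in B}B(x,1)$, and fix the trajectories of the sites outside $B$. For $\xi,\zeta\in\{-1,1\}^B$, define
\[\mathcal Z_t(\xi,\zeta)=Q_\xi\Big(\mathbf 1_{\{\gamma_t|_B=\zeta\}}\prod_{y\in\bar B}W_y\Big),\]
where, under $Q_\xi$, the spins of $B$ start from $\xi$ and flip independently at rate $1$.

\begin{lem}\label{lem:bridge}
There is $K\geqslant2$, depending only on $\kappa$ and $\Delta$, with the following property. If $t\in(0,1]$ and the pairs $(\xi,\zeta)$ and $(\xi',\zeta')$ differ only at one site $x$, then
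\[\mathcal Z_t(\xi,\zeta)\leqslant\frac Kt\,e^{KN_*}\mathcal Z_t(\xi',\zeta'),\qquad N_*=\max_{y\in\bar B\setminus B}N_y ,\]
with $N_*=0$ if $\bar B=B$.
\end{lem}

\begin{proof}
Let $\hat\E$ be the expectation under the probability measure whose density with respect to $Q_\xi$ is proportional to the integrand of $\mathcal Z_t(\xi,\zeta)$. We first bound $m=\max_{z\in B}\hat\E N_z$, which is finite because this density is bounded.

Fix $z\in B$ and the trajectories of all other sites. The part of the weight that depends on the trajectory of $z$ is $F_z=\prod_{y\in B(z,1)}W_y$. With $S_z=\sum_{y\sim z}N_y$, it satisfies $\kappa^{N_z+S_z}\leqslant F_z\leqslant e^\Delta$. Let $J_z(\xi_z,\zeta_z)$ be the integral of $F_z\mathbf 1_{\{\gamma_t(z)=\zeta_z\}}$ over the trajectory of $z$ started at $\xi_z$. Let $i=\mathbf 1_{\{\xi_z\neq\zeta_z\}}$. Keeping only the trajectories with $N_z=i$ for the lower bound, we get
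\begin{equation}\label{eq:J}
e^{-t}t^i\kappa^{1+S_z}\leqslant J_z(\xi_z,\zeta_z)\leqslant e^\Delta .
\end{equation}
Hence, for $\alpha>0$,
\[\hat\E\big(e^{\alpha N_z}\,\big|\,\text{other sites}\big)\leqslant\frac{e^{\Delta}e^{-t}\sum_{j\geqslant i}(te^\alpha)^j/j!}{e^{-t}t^i\kappa^{1+S_z}}\leqslant e^{\Delta+e^\alpha}\kappa^{-1-S_z}.\]
By Jensen's inequality, and since $\hat\E S_z\leqslant\Delta(m+N_*)$,
\[\alpha m\leqslant\Delta+e^\alpha+|\ln\kappa|\big(1+\Delta(m+N_*)\big).\]
With $\alpha=1+2\Delta|\ln\kappa|$, this gives $m\leqslant m_0+N_*$, where $m_0$ depends only on $\kappa$ and $\Delta$. Finally, by \eqref{eq:J} and Jensen's inequality again,
\[\frac{\mathcal Z_t(\xi',\zeta')}{\mathcal Z_t(\xi,\zeta)}=\hat\E\,\frac{J_x(\xi'_x,\zeta'_x)}{J_x(\xi_x,\zeta_x)}\geqslant te^{-1-\Delta}\,\hat\E\,\kappa^{1+S_x}\geqslant te^{-1-\Delta}\kappa^{1+\Delta(m_0+2N_*)}.\qedhere\]
\end{proof}

\begin{cor}\label{cor:harnack}
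For all continuous $F\geqslant0$, all $x,\sigma$, all $t>0$ and all stationary $\mu$,
\[P_tF(\sigma^x)\leqslant\frac K{t\wedge1}P_tF(\sigma),\qquad\int F(\sigma^x)\mu(\dd\sigma)\leqslant K\mu(F).\]
\end{cor}

\begin{proof}
Suppose that $V$ is finite and take $B=V$. Then $\mathcal Z_t$ is the transition kernel. Lemma~\ref{lem:bridge} gives the first inequality for $t\leqslant1$, as well as $P_1(F^x)\leqslant KP_1F$ with $F^x(\sigma)=F(\sigma^x)$. For infinite $V$, apply this to the finite systems obtained by freezing the spins outside a large finite set, and pass to the limit by Lemma~\ref{lem:speed}(b). The semigroup property and stationarity conclude the proof.
\end{proof}

\begin{prop}\label{prop:short}
For every $T>0$, $\int_0^TI(t)\dd t\leqslant Ce^{CT}\D(\sqrt f)$.
\end{prop}

\begin{proof}
Let $\psi(\sigma,\sigma')=(\sqrt{f_t(\sigma)}-\sqrt{f_t(\sigma')})^2$ and $G_x(\sigma)=\psi(\sigma,\sigma^x)$. The function $(r,r')\mapsto(\sqrt r-\sqrt{r'})^2$ is convex, so
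\[\partial_tG_x(\sigma)\leqslant\sum_y\int_0^1\big(\psi(\varphi_{y,u}\sigma,\varphi_{y,u}\sigma^x)-G_x(\sigma)\big)\dd u .\]
If $y\notin B(x,1)$, then $\varphi_{y,u}$ commutes with the flip at $x$, and the term of index $y$ is the same as in $LG_x(\sigma)$. If $y\in B(x,1)$, the term of index $y$ in $LG_x(\sigma)$ is at least $-G_x(\sigma)$, and the triangle inequality bounds $\psi(\varphi_{y,u}\sigma,\varphi_{y,u}\sigma^x)$. We obtain
\[(\partial_t-L)G_x(\sigma)\leqslant3\sum_{y\in B(x,1)}\big(G_y(\sigma)+G_x(\sigma)+G_y(\sigma^x)\big).\]
Integrate against $\mu$ and in time, use Corollary~\ref{cor:harnack} for the last term, and sum over $x$. Grönwall's lemma then gives $\D(\sqrt{f_t})\leqslant e^{3\Delta(K+2)t}\D(\sqrt f)$.

By considering separately $q\leqslant4$ and $q\geqslant4$, one checks that $\ell(q)\leqslant(9+4\ln_+q)(\sqrt q-1)^2$. Since $q_x\leqslant K/(t\wedge1)$ and $f_t(\sqrt{q_x}-1)^2=G_x$,
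\[I(t)\leqslant\Big(9+4\ln\frac K{t\wedge1}\Big)\D(\sqrt{f_t}).\]
The logarithm is integrable at $0$, which ends the proof.
\end{proof}

\subsection{Large increments}\label{sec:large}

The entropy of $f$ is the smallest cost at which one can tilt the noise so that the process ends with law $f\mu$. The optimal tilt is Föllmer's drift; see \cite{Lehec}, and \cite{ELL} for Markov chains. We compare it with the tilt obtained by switching off its large part. A large control applied long before the final time has a definite cost but almost no effect, and this will contradict optimality.

Let $\Pi$ be a Poisson process of intensity $1$ on $V\times\R_+\times[0,1]\times\R_+$, relative to some filtration. Given a bounded non-negative predictable field $\theta_s(x,u)$, define the set of marks
\[\omega^\theta=\{(x,s,u):(x,s,u,z)\in\Pi\text{ for some }z\leqslant\theta_s(x,u)\},\]
and let $\Phi^\theta_t$ be the flow that it drives. The same marks are used for all initial conditions. We first check that contraction survives a small tilt.

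\begin{lem}\label{lem:robust}
There are $\delta_0,\rho\in(0,1)$, depending only on $\kappa,v,t_0$, such that, if $|\theta-1|\leqslant\delta_0$, then for all $\sigma,\sigma'$ and $t$,
\[\E\,d_H(\Phi^\theta_t\sigma,\Phi^\theta_t\sigma')\leqslant Ce^{-\rho t}d_H(\sigma,\sigma').\]
The same bound holds for the flow started at a stopping time, conditionally on the past. In particular, $a(t)\leqslant Ce^{-\rho t}$.
\end{lem}

\begin{proof}
Take $\sigma'=\sigma^x$ first. Both $\omega^\theta$ and $\omega^1$ are contained in $\omega^2$, to which we apply Lemma~\ref{lem:speed} on $[0,t_0]$. Let $k_*$ be the first $k$ for which $\mathcal A(x,k)$ fails. Up to time $t_0$ the number of disagreements is at most $v(k_*)$, and $\E\,v(k_*)^2\leqslant C$.

Consider the event that no $\mathcal A(y,k)$ with $y\in B(x,k)$ occurs, and that $\Pi$ has no point in $B(x,2k)\times[0,t_0]\times[0,1]\times[1-\delta_0,1+\delta_0]$. On this event, the disagreements stay in $B(x,k)$, and the flows $\Phi^\theta$ and $\Phi^1$ coincide there. Its complement has probability at most $Cv(k)e^{-k}+2\delta_0t_0v(2k)$. By the Cauchy--Schwarz inequality,
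\[\E\,d_H(\Phi^\theta_{t_0}\sigma,\Phi^\theta_{t_0}\sigma^x)\leqslant a(t_0)+C\big(v(k)e^{-k}+\delta_0v(2k)\big)^{1/2}.\]
Choosing $k$ large and then $\delta_0$ small makes this at most $1/2$.

After a stopping time, $\Pi$ is again a Poisson process independent of the past, and $\theta$ is still predictable. So the same estimates hold conditionally. It remains to use the triangle inequality and to iterate over intervals of length $t_0$.
\end{proof}

We now describe the optimal tilt. Fix $\tau>1$, and for $s\in[0,\tau-1]$ set
\[r_s(x,u,\sigma)=\frac{f_{\tau-s}(\varphi_{x,u}\sigma)}{f_{\tau-s}(\sigma)}.\]
This ratio equals $q_x(\tau-s,\sigma)$ for a set of $u$ of measure $c_x(\sigma)$, and equals $1$ otherwise. It is at most $K$ by Corollary~\ref{cor:harnack}. Since $\partial_tf_t=Lf_t$, any evolution $Y$ driven by some $\omega^\vartheta$ satisfies, for $S\leqslant\tau-1$,
\begin{equation}\label{eq:ito}
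\ln\frac{f_{\tau-S}(Y_S)}{f_\tau(Y_0)}=\sum_{\substack{(x,s,u)\in\omega^\vartheta\\ s\leqslant S}}\ln r_s(x,u,Y_{s-})-\int_0^S\sum_x\int_0^1\big(r_s(x,u,Y_s)-1\big)\dd u\,\dd s .
\end{equation}
The sums converge absolutely by \eqref{eq:summable}.

Let $X$ be the evolution driven by $\omega^\theta$ with the feedback
\begin{equation}\label{eq:feedback}
\theta_s(x,u)=r_s(x,u,X_{s-}).
\end{equation}
By \eqref{eq:summable}, there are only finitely many points of $\Pi$ whose acceptance depends on $X$, so $X$ is defined by induction along these points. By Girsanov's theorem for point processes \cite{Bremaud} and \eqref{eq:ito}, given $X_0=\sigma$, the law of $\omega^\theta$ on $[0,S]$ has density
\begin{equation}\label{eq:doob}
f_{\tau-S}(\Phi_S\sigma)/f_\tau(\sigma)
\end{equation}
with respect to the Poisson law. In other words $X$ is a Doob transform. In particular, if $X_0$ has law $f_\tau\mu$, then $X_s$ has law $f_{\tau-s}\mu$.

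\begin{prop}\label{prop:large}
For all $\delta\in(0,\delta_0]$,
\[\int_1^\infty I_>(t)\dd t\leqslant\frac C\delta\int_1^\infty e^{-\rho t}I_>(t)\dd t .\]
\end{prop}

\begin{proof}
Let $S=\tau-1$, and let $X_0$ have law $f_\tau\mu$. With $\theta$ as in \eqref{eq:feedback}, set $\tilde\theta=\theta$ where $|\theta-1|\leqslant\delta$, and $\tilde\theta=1$ elsewhere. Let $Y$ start from $X_0$ and be driven by $\omega^{\tilde\theta}$.

For $\vartheta,r>0$ we have $\vartheta\ln r-r+1\leqslant\ell(\vartheta)$, with equality if $r=\vartheta$. Taking expectations in \eqref{eq:ito} for $X$ and for $Y$ therefore gives
\begin{align*}
\E\ln\frac{f_1(X_S)}{f_\tau(X_0)}&=\E\int_0^S\sum_x\int_0^1\ell(\theta_s)\dd u\,\dd s=\int_1^\tau I(t)\dd t,\\
\E\ln\frac{f_1(Y_S)}{f_\tau(X_0)}&\leqslant\E\int_0^S\sum_x\int_0^1\ell(\tilde\theta_s)\dd u\,\dd s=\int_1^\tau I_\leqslant(t)\dd t .
\end{align*}
In the second line we used that $\tilde\theta_s$ is a function of $X_{s-}$. Subtracting, and using Corollary~\ref{cor:harnack},
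\begin{equation}\label{eq:cost}
\int_1^\tau I_>(t)\dd t\leqslant\E\ln\frac{f_1(X_S)}{f_1(Y_S)}\leqslant(\ln K)\,\E\,d_H(X_S,Y_S).
\end{equation}

Let $s_1<\dots<s_J$ be the times of the finitely many marks that belong to only one of $\omega^\theta$ and $\omega^{\tilde\theta}$. Let $Y^j$ be equal to $X$ up to and including time $s_j$, and be driven by $\omega^{\tilde\theta}$ afterwards. With $Y^0=Y$, we have $Y^J=X$. At the stopping time $s_j$, the processes $Y^{j-1}$ and $Y^j$ differ at one site at most. From then on, both are driven by $\omega^{\tilde\theta}$, and $|\tilde\theta-1|\leqslant\delta_0$. By Lemma~\ref{lem:robust},
\[\E\,d_H(X_S,Y_S)\leqslant C\,\E\sum_{j=1}^Je^{-\rho(S-s_j)}=C\,\E\int_0^Se^{-\rho(S-s)}\sum_x\int_0^1|\theta_s-\tilde\theta_s|\dd u\,\dd s .\]
Since $\ell$ is convex, $\ell(1)=0$ and $\ell(1\pm\delta)\geqslant\delta^2/4$, we have $|q-1|\leqslant4\ell(q)/\delta$ whenever $|q-1|>\delta$. Hence the right-hand side is at most $C\delta^{-1}\int_1^\tau e^{-\rho t}I_>(t)\dd t$. Insert this in \eqref{eq:cost} and let $\tau\to\infty$.
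\end{proof}

\subsection{Small increments}\label{sec:small}

Here we write $\nabla_xP_Tg(\sigma)$ as the covariance of $g(\Phi_T\sigma)$ with a weight $Z$, as in a Bismut formula. We need $Z$ to be both small and local. We obtain it as the likelihood ratio between the initial conditions $\sigma^x$ and $\sigma$, for an observer who sees the final configuration and the whole trajectory outside a ball around $x$.

\begin{prop}\label{prop:small}
There are $T\geqslant1$ and $\delta\in(0,\delta_0]$, depending only on $\kappa,v,t_0$, such that for all $t\geqslant1$,
\[I_\leqslant(t+T)\leqslant\frac1{4T}\int_t^{t+T}I(s)\dd s .\]
\end{prop}

\begin{proof}
The time $T\geqslant1$ is chosen at the end, and the constants $C$ do not depend on it. Fix $t\geqslant1$ and $\sigma\in\Omega$, and write $q_x=q_x(t+T,\sigma)$. Let $\PP$ be the Poisson law of the marks on $[0,T]$, and let
\[\nu=\frac{f_t(\Phi_T\sigma)}{f_{t+T}(\sigma)}\,\PP .\]
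By \eqref{eq:doob} with $\tau=t+T$, $\nu$ is the law of some $\omega^\theta$ with $\theta\leqslant K$. Thus, under $\nu$ as well as under $\PP$, the marks can be realised as a subset of a Poisson process of intensity $K$.

\medskip
\noindent\textbf{Step 1: the weight.} Fix $x\in V$, and set $R=k_T$, $B=B(x,R)$ and $A=v(R+2)$. For a trajectory $\gamma$ on $[0,T]$, define
\[Z(\gamma)=\frac{\mathcal Z_T(\sigma^x|_B,\gamma_T|_B)}{\mathcal Z_T(\sigma|_B,\gamma_T|_B)}-1 ,\]
where the trajectories outside $B$ are those of $\gamma$. This is a function of $\gamma_T|_B$ and of the trajectories in $B(x,R+2)\setminus B$ only.

For $k\geqslant R+2$, let $\Phi^{(k)}$ be the flow that uses only the marks in $B(x,k)$. Its trajectory has density $\prod_{y\in B(x,k)}W_y$ with respect to independent flips in $B(x,k)$, and the factors with $y\notin\bar B$ do not depend on the spins in $B$. Let $F$ be a bounded function of the final configuration and of the trajectories outside $B$. Integrating out the trajectories inside $B$ gives
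\begin{equation}\label{eq:ibp}
\E F(\Phi^{(k)}\sigma^x)-\E F(\Phi^{(k)}\sigma)=\E\big(F(\Phi^{(k)}\sigma)Z_k\big),\qquad Z_k:=Z(\Phi^{(k)}\sigma).
\end{equation}
Set also $Z_\infty=Z(\Phi\sigma)$.

Decompose $\mathcal Z_T$ according to the state of $B$ at time $1$, and apply Lemma~\ref{lem:bridge} on $[0,1]$. This gives $|Z_k|\leqslant Ke^{KN}$, where $N$ is the largest number of marks that a site of $\bar B$ receives during $[0,1]$. Bounding the maximum over the sites by a sum, we get
\begin{equation}\label{eq:moment}
\E Z_k^4+\E_\nu Z_k^4\leqslant CA,\qquad R+2\leqslant k\leqslant\infty .
\end{equation}
Let $k_0=2\lceil e\Delta KT+R+2\rceil$, so that $T\leqslant k_0\leqslant CT$. For $k\geqslant k_0$, apply Lemma~\ref{lem:speed}(b), with radius $k-R-2$, at each site of $B(x,R+2)$. The event $\{Z_k\neq Z_\infty\}$ then has probability at most $2Ae^{-k/2}$ under both measures. With \eqref{eq:moment}, this yields
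\begin{equation}\label{eq:local}
\E(Z_k-Z_\infty)^2+\E_\nu(Z_k-Z_\infty)^2\leqslant CAe^{-k/4},\qquad k\geqslant k_0 .
\end{equation}

\medskip
\noindent\textbf{Step 2: the weight is small.} Almost surely, the trajectory of each site under $\Phi^{(k)}$ equals its trajectory under $\Phi$ for $k$ large. By dominated convergence, we may let $k\to\infty$ in \eqref{eq:ibp} for $F=1$, $F=f_t(\gamma_T)$ and $F=\mathrm{sign}(Z)$. The first two choices give
\begin{equation}\label{eq:score}
q_x-1=\E_\nu Z_\infty-\E Z_\infty .
\end{equation}
For the third one, note that $F(\Phi\sigma^x)=F(\Phi\sigma)$ if the two evolutions always agree outside $B$ and have merged by time $T$. Therefore
\[\E|Z_\infty|\leqslant2\big(a(T)+2e^{-T}\big)\leqslant Ce^{-\rho T}.\]
Set $\eta=e^{-\rho T/4}$. Hölder's inequality gives $\E Z_\infty^2\leqslant(\E|Z_\infty|)^{2/3}(\E Z_\infty^4)^{1/3}$. Together with \eqref{eq:moment} and \eqref{eq:local}, this shows that
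\begin{equation}\label{eq:smallZ}
\E Z_{k_0}^2\leqslant CA\eta .
\end{equation}

\medskip
\noindent\textbf{Step 3: local entropies.} Let $h_{x,k}^2$ be the relative entropy of $\nu$ with respect to $\PP$ when both are restricted to the marks in $B(x,k)$. The measure $\PP$ is a product over the sites, and each site belongs to at most $v(k)$ of these balls. Shearer's inequality for relative entropy (see \cite{MT}) states that, in this situation,
\begin{equation}\label{eq:shearer}
\sum_xh_{x,k}^2\leqslant v(k)H(\nu|\PP).
\end{equation}
Let $g$ be the density of the restriction of $\nu$ to the marks in $B(x,k)$, and let $U$ be a function of these marks. Write $g-1=(\sqrt g-1)(\sqrt g+1)$, and recall that $\E(\sqrt g-1)^2\leqslant\E(g\ln g)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hellinger}
|\E_\nu U-\E U|\leqslant h_{x,k}\big(2\E_\nu U^2+2\E U^2\big)^{1/2}.
\end{equation}

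Take $\delta=\min(\delta_0,\eta^{3/2})$. We claim that
\begin{equation}\label{eq:claim}
(q_x-1)^2\wedge\delta^2\leqslant CA\Big(\eta\,h_{x,k_0}^2+\sum_{k\geqslant k_0}e^{-k/8}h_{x,k+1}^2\Big).
\end{equation}
If $h_{x,k_0}>\eta$, this is clear, because $\delta^2\leqslant\eta^3\leqslant\eta h_{x,k_0}^2$.

Suppose that $h_{x,k_0}\leqslant\eta$. Applying \eqref{eq:hellinger} to $U=Z_{k_0}^2$, and using \eqref{eq:moment} and \eqref{eq:smallZ}, we find $\E_\nu Z_{k_0}^2\leqslant CA\eta$. Now write $Z_\infty=Z_{k_0}+\sum_{k\geqslant k_0}(Z_{k+1}-Z_k)$ in \eqref{eq:score}, and apply \eqref{eq:hellinger} to each term. With \eqref{eq:local},
\[|q_x-1|\leqslant C\sqrt A\Big(\sqrt\eta\,h_{x,k_0}+\sum_{k\geqslant k_0}e^{-k/8}h_{x,k+1}\Big).\]
The claim follows by the Cauchy--Schwarz inequality.

\medskip
\noindent\textbf{Step 4: summation.} Summing \eqref{eq:claim} over $x$ and using \eqref{eq:shearer},
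\[\sum_x(q_x-1)^2\wedge\delta^2\leqslant Cv(R+2)\Big(e^{-\rho T/4}v(k_0)+\sum_{k\geqslant k_0}e^{-k/8}v(k+1)\Big)H(\nu|\PP).\]
Since $R\leqslant CT$, $T\leqslant k_0\leqslant CT$ and $v$ is subexponential, the factor in front of $H(\nu|\PP)$ decays exponentially in $T$. We fix $T$ so that it is at most $1/(4T)$, which also fixes $\delta$.

To conclude, observe that $c_x\ell(q_x)\mathbf 1_{\{|q_x-1|\leqslant\delta\}}\leqslant(q_x-1)^2\wedge\delta^2$, and that
\[f_{t+T}(\sigma)H(\nu|\PP)=P_T(f_t\ln f_t)(\sigma)-f_{t+T}(\sigma)\ln f_{t+T}(\sigma).\]
Multiplying by $f_{t+T}(\sigma)$ and integrating against $\mu$ gives
\[I_\leqslant(t+T)\leqslant\frac1{4T}\big(\Ent(f_t)-\Ent(f_{t+T})\big).\]
By \eqref{eq:dissipation}, this is the announced bound.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of $(i)\Rightarrow(iii)$ in Theorem~\ref{thm:main}]
By $(ii)$, $f_t\to1$ uniformly, so that $\Ent(f_1)=\int_1^\infty I(t)\dd t$. Take $T$ and $\delta$ from Proposition~\ref{prop:small}. Integrating that proposition over $t\geqslant1$ gives
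\[\int_{1+T}^\infty I_\leqslant(t)\dd t\leqslant\frac14\Ent(f_1).\]
Let $C_1=C/\delta$ be the constant of Proposition~\ref{prop:large}, and choose $T'\geqslant1+T$ such that $C_1e^{-\rho T'}\leqslant1/4$. Then
\[\int_1^\infty I_>(t)\dd t\leqslant C_1\int_1^{T'}I(t)\dd t+\frac14\Ent(f_1).\]
Adding these two bounds and $\int_1^{1+T}I_\leqslant\leqslant\int_1^{T'}I$, we obtain $\Ent(f_1)\leqslant2(1+C_1)\int_1^{T'}I(t)\dd t$. By \eqref{eq:dissipation} and Proposition~\ref{prop:short},
\[\Ent(f)\leqslant2(1+C_1)\int_0^{T'}I(t)\dd t\leqslant C_{LS}\,\D(\sqrt f),\]
where $C_{LS}$ depends only on $\kappa$, $v$ and $t_0$. By homogeneity, the normalisation $\mu(f)=1$ can be dropped. For an arbitrary local $g$, take $f=g^2+1/n$, note that $|\nabla_x\sqrt f|\leqslant|\nabla_xg|$, and let $n\to\infty$.
\end{proof}

\section{Application to non-equilibrium steady states}\label{sec:appli}

In this section, $V$ is either $\Z^d$ or a $d$-dimensional discrete torus. The rates have a given finite range and satisfy $0<c_-\leqslant c_x(\sigma)\leqslant c_+$.

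\subsection{Criteria on the flip rates}

Define
\begin{gather*}
\varepsilon=\inf_{x,\sigma}\big(c_x(\sigma)+c_x(\sigma^x)\big),\qquad M=\sup_x\sum_{y\neq x}\|\nabla_yc_x\|_\infty,\\
\varrho=\inf_{x,\sigma}\Big(c_x(\sigma)+c_x(\sigma^x)-\sum_{y\neq x}|\nabla_xc_y(\sigma)|\Big).
\end{gather*}
The first two are the constants of \cite[Chapter I]{Liggett}. The third is the Ollivier curvature of the process for the Hamming distance.

\begin{prop}\label{prop:criteria}
The stationary measure is unique and satisfies \eqref{eq:LSI} in each of the following cases.
\begin{enumerate}
\item $M<\varepsilon$.
\item $\varrho>0$.
\item The system is attractive and satisfies $(v)$ of Theorem~\ref{thm:main}. This last condition is also necessary.
\item The rates are close enough, in the uniform norm, to those of a system with the same range that falls under one of the previous cases.
\end{enumerate}
The constant $C_{LS}$, and the admissible distance in the last case, depend only on $d$, the range, $c_\pm$ and the constants in the relevant condition. In particular they do not depend on the size of the torus.
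\end{prop}

\noindent\textbf{Remarks:}
\begin{itemize}
\item The third case applies to noisy majority rules, such as Toom's rule in continuous time, and to sums of ferromagnetic heat-bath generators at different temperatures. For these models, the set of parameters where \eqref{eq:LSI} holds is exactly the exponentially ergodic phase.
\item In the last case, the perturbed system need be neither attractive nor reversible. For Ising dynamics, the stability of ergodicity under such perturbations was proved by Crawford and De Roeck \cite{CDR}.
\end{itemize}

\begin{proof}
Rescale time and use the threshold updates of Section~\ref{sec:general}, so that Assumption~\ref{assu} holds. We have $|\nabla_xp_x(\sigma)|=1-c_x(\sigma)-c_x(\sigma^x)$, and $|\nabla_yp_x|=|\nabla_yc_x|$ for $y\neq x$.

In the first case, \eqref{eq:threshold} gives $m_x'\leqslant-m_x+(1-\varepsilon+M)\sup_ym_y$. Hence $m_x(t)\leqslant e^{-(\varepsilon-M)t}$, which is $(ii)$.

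In the second case, the triangle inequality gives $\sum_y|p_y(\sigma)-p_y(\sigma')|\leqslant(1-\varrho)d_H(\sigma,\sigma')$. Summing \eqref{eq:threshold} over the sites yields $a(t)\leqslant e^{-\varrho t}$, hence $(i)$.

The third case is contained in Theorem~\ref{thm:main}.

In the last case, the reference system satisfies $\Cont(t_0)$ for some $t_0$. Suppose that the rates differ by at most $\delta$. Then the updates of the two systems at a site $y$ coincide, unless $u$ belongs to a set $U_y$ of measure at most $2^\Delta\delta$. Repeat the proof of Lemma~\ref{lem:robust}, now requiring that there is no mark $(y,s,u)$ with $y\in B(x,2k)$, $s\leqslant t_0$ and $u\in U_y$. For $\delta$ small, the perturbed system has $a(t_0)\leqslant1/2$, so it satisfies $\Cont(2t_0)$.
\end{proof}

\subsection{The contact process with spontaneous infection}

For the rates \eqref{eq:contact}, the condition $M<\varepsilon$ reads $2d\beta<1+h$. The next result has no such restriction, and in particular covers supercritical infection rates with arbitrarily small $h$.

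\begin{cor}\label{cor:contact}
For all $d\geqslant1$ and all $h,\beta>0$, the stationary measure of the process \eqref{eq:contact}, on $\Z^d$ or on any $d$-dimensional torus, satisfies \eqref{eq:LSI} with a constant depending only on $d$, $h$ and $\beta$.
\end{cor}

\begin{proof}
The system is attractive, so it suffices to check $(v)$. This condition involves only the law of the process, and we may use the usual graphical construction with infection arrows, recoveries and spontaneous infections.

The processes started from $\mathbf 1$ and from $-\mathbf 1$ can differ at $(x,t)$ only if some infection path joins time $0$ to $(x,t)$ and no such path meets a spontaneous infection. Condition on the arrows and the recoveries, and select one such path if there is any. Its total duration is $t$, so it avoids all spontaneous infections with probability $e^{-ht}$. By monotonicity, $(v)$ holds with $C=2$ and $\rho=h$.
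\end{proof}

\end{document}
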